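\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[margin=1.05in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\E{\mathbb E}\def\P{\mathbb P}\def\Z{\mathbb Z}
\def\L{\mathcal L}\def\N{\mathcal N}\def\G{\mathcal G}\def\c{\mathbf c}
\DeclareMathOperator{\dev}{dev}
\setlist[enumerate]{label=(\roman*)}

\title[The weighted interchange process in two dimensions]{Limit distributions for the weighted interchange process and the quantum Heisenberg ferromagnet in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the two-dimensional interchange process at a large time $\beta$, weighted by $\theta\ge1$ to the number of cycles. We prove that the logarithm of the length of the cycle of a given site, divided by $4\pi\beta/\theta$, is asymptotically uniform on $[0,1]$. For $\theta=2$ the model represents the spin-$\frac12$ quantum Heisenberg ferromagnet, and this law was suggested by Elboim and Peled. We deduce that the magnetization in the field $e^{-a\beta}$ tends to $\frac12\max(1-\frac a{2\pi},0)$, and that the susceptibility is at least $e^{(2\pi-o(1))\beta}$, with the exponent predicted by modified spin-wave theory. The main tool is an exact renormalization map acting on Eulerian multigraphs of large degree.
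\end{abstract}
\maketitle

\section{Introduction}
We study the cycles of the interchange process in two dimensions, with a weight on their number. The background is discussed in Section~\ref{sec:background}. We begin with the model and the results.

Let $\beta>0$ and $\theta\ge1$. Give each edge of the torus $(\Z/N\Z)^2$ an independent Poisson clock of rate $1$ on $[0,\beta]$. Place a particle at each site, exchange the particles at the ends of an edge whenever it rings, and let $\pi$ be the resulting permutation. Write $\P_1$ for the law of the clocks, and $\P_\theta$ for the law whose density with respect to $\P_1$ is proportional to $\theta^{C(\pi)}$, where $C(\pi)$ is the number of cycles. When the times $0$ and $\beta$ are identified, the trajectories close into \emph{loops}, one for each cycle. Let $L_1$ be the length of the cycle of the origin and $D_1$ the spatial diameter of its loop.

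\begin{thm}[Cycle lengths]\label{thm:cycles}
Fix $\theta\ge1$. Under $\P_\theta$, as $\beta\to\infty$ with $N\ge e^{2\pi\beta/\theta}$,
\[
\frac{\theta\log L_1}{4\pi\beta}\overset d\longrightarrow U[0,1]\qquad\text{and}\qquad\frac{\theta\log(1+D_1)}{2\pi\beta}\overset d\longrightarrow U[0,1].
\]
\end{thm}

The spin-$\frac12$ Heisenberg ferromagnet on the same torus has the Hamiltonian
\[
H=\sum_{\{x,y\}:\,x\sim y}\big(\tfrac12-2\,\mathbf S_x\cdot\mathbf S_y\big)-h\sum_xS^3_x .
\]
Let $m(\beta,h)=\langle S_0^3\rangle$ be its magnetization at inverse temperature $\beta$. At $h=0$, define the susceptibility $\chi$ and the second-moment correlation length $\xi$ by
\[
\chi=\beta\sum_x\langle S_0^3S_x^3\rangle,\qquad \xi^2=\frac\beta\chi\sum_x|x|^2\langle S_0^3S_x^3\rangle .
\]

\begin{thm}[Heisenberg ferromagnet]\label{thm:magnet}
As $\beta\to\infty$ with $N\ge e^{\pi\beta}$:
\begin{enumerate}
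\item For every $a>0$, $\ m(\beta,e^{-a\beta})\to\frac12\max\big(1-\frac a{2\pi},0\big)$.
\item $\chi\ge e^{(2\pi-o(1))\beta}$ and $\xi\ge e^{(\pi-o(1))\beta}$.
\end{enumerate}
\end{thm}

\subsection{Extensions and remarks}
\begin{itemize}[leftmargin=*]
\item Thermodynamic limit: The convergence is uniform in $N$, so one may let $N\to\infty$ first. The law of $D_1$ is also insensitive to boundary conditions, see Proposition~\ref{prop:diam}.
\item Asymptotic freedom: The proof shows that the stiffness at distance $s$ is $\beta-\frac\theta{2\pi}\log s+o(\beta)$, for as long as this quantity is of order $\beta$. See Theorem~\ref{thm:flow}.
\item What is not proved: We do not obtain matching upper bounds on $\chi$ and $\xi$. They depend on the tail of $L_1$ beyond $e^{2\pi\beta}$, which Theorem~\ref{thm:cycles} does not control. We also do not treat higher spin or $\theta<1$.
\end{itemize}

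\subsection{Physics background, previous results and related models}\label{sec:background}
\subsubsection{Background and previous results}
T\'oth \cite{Toth} showed that $\P_2$ represents the ferromagnet. With $\ell$ ranging over the cycle lengths,
\begin{equation}\label{eq:toth}
\langle S_0^3S_x^3\rangle_{h=0}=\tfrac14\P_2(0,x\text{ share a cycle}),\qquad \frac{Z(\beta,h)}{Z(\beta,0)}=\E_2\prod_{\ell}\cosh\frac{\beta h\ell}2 .
\end{equation}
Elboim and Peled \cite{EP} proved a uniform limit law for $\log L_1$ in the integrable model of planar Euclidean random permutations. In \cite[Section~1.2]{EP} they proposed it for the interchange process with $\theta=1$ and $\theta=2$, and pointed out its relation to a susceptibility exponential in $\beta$. Theorem~\ref{thm:cycles} confirms both proposals and identifies the constants.

The exponents in Theorem~\ref{thm:magnet} are those predicted by Takahashi \cite{Tak}, Arovas and Auerbach \cite{AA}, and Kopietz and Chakravarty \cite{KC}. Earlier rigorous results in two dimensions include the absence of spontaneous magnetization \cite{MW}, power-law upper bounds on correlations \cite{KT}, and the leading order of the free energy \cite{NS,K1}. We know of no earlier exponential lower bound on $\chi$. In higher dimensions, infinite cycles for $\theta=1$ were found by Elboim and Sly \cite{ES} for $d\ge5$ and by Klippel \cite{K2} for $d\ge3$. The latter work builds on the proof of spontaneous magnetization in \cite{OAI1}.

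\subsubsection{Sigma models}
Oriented loop models with weight $\theta$ are expected to be described by the $\mathbb{CP}^{\theta-1}$ sigma model \cite{Nahum}. The coefficient $\theta/2\pi$ is the one-loop coefficient of that model, computed for $\theta=2$ by Polyakov \cite{Pol}. Exponential decay for the classical Heisenberg model was recently proved in \cite{OAI2,DHY}. We do not use these results.

\subsubsection{The method}
We replace the loop configuration by a multigraph whose vertices have degree of order $\beta$, each vertex joining its incoming and outgoing edges by a hidden permutation. Given everything else, such a permutation has the Ewens law. Hence lines follow a Markov chain up to an explicit correction of order $1/\beta$, whatever happens far away. Revealing the permutations is a noisy Gaussian elimination, with a drift proportional to $\theta$. We show how to create vertices of the same degree on a coarser lattice, so that the operation can be iterated a number of times of order $\beta$.

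Several ingredients are borrowed. The block operator of Section~\ref{sec:forms} is that of Bell and Wilson \cite{BW}, used rigorously in \cite{GK,Bal}. Random elimination is treated as a martingale in \cite{KS}. The handling of rare defects follows the usual pattern of multiscale analysis, as in \cite{BK}. The vanishing of our drift at $\theta=0$ is a counterpart of the determinant identity in \cite{OAI1}. The mixing arguments use ideas from \cite{AD,DS}.

\section{Preliminaries}\label{sec:prelim}
{\bf Constant policy:} We fix $\theta\ge1$ and $\epsilon_0>0$, and limits are taken as $\beta\to\infty$. The parameters $\epsilon,\ell,c_1,\alpha,\eta_*,\lambda,M,\eta_0$ are chosen in this order, with $\ell,\lambda,M$ large, $\lambda$ odd, and the others small. Constants $C,c$ never depend on $\beta$, $M$, $\eta_0$ or the scale. In Section~\ref{sec:step} and in the proof of Theorem~\ref{thm:flow} they are also independent of $\lambda$, except in front of negative powers of $\beta$. We ignore rounding to integers.

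{\bf Notation:} Distances are in the supremum norm. We set
\[
\rho=\log^2\beta,\qquad\Gamma=\beta^{2\epsilon},\qquad\lambda^J=\beta^{1/100}.
\]
\emph{With high probability} means with probability at least $1-\beta^{-300}$. The basic estimates below have failure probability at most $\beta^{-400}$, which leaves room for union bounds.

{\bf Negative dependence:} Let a deterministic set of particles move by independent clocks and fixed permutations, with particles possibly created or absorbed at prescribed places. By \cite{BBL} the resulting occupation variables are strongly Rayleigh. In particular their non-negative linear combinations, and the number of absorbed particles, satisfy the Chernoff bounds for independent variables.

\subsection{Networks}
A \emph{network} is a finite directed multigraph in which each vertex has equal in- and out-degree. An edge $e$ has tail $e^-$ and head $e^+$. A \emph{routing} assigns to each vertex $v$ a bijection $\sigma_v$ from its in-edges to its out-edges. It splits the edges into cycles, and the \emph{$\theta$-law} gives it weight $\theta^{\#\text{cycles}}$. Following the routing from an edge yields a \emph{line}. A \emph{Markov line} instead chooses an independent uniform out-edge at each step.

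If we reveal that $\sigma_v(a)=c$ and concatenate $a$ with $c$, we obtain again a network with the $\theta$-law. To \emph{resolve} $v$ is to do this for all its in-edges. All statements about lines also hold backwards.

\begin{lemma}\label{lem:ewens}
Let $v$ have degree $d$ and condition on the bijections at all other vertices. Let $w(c)$ be the in-edge through which the line from the out-edge $c$ first returns to $v$.
\begin{enumerate}
\item $\P(\sigma_v(a)=c)=\big(1+(\theta-1)\mathbf 1_{w(c)=a}\big)/(d-1+\theta)$.
\item The number $Y$ of cycles through $v$ satisfies $\E2^Y\le d^C$. Also, $\sigma_v$ can be coupled with a uniform bijection so that they differ in at most $3Y'$ places, where $\E2^{Y'}\le d^C$.
\item Deleting self-loops at $v$ preserves the $\theta$-law. They can be inserted by a rule involving only $\sigma_v$ and independent randomness. In particular we may attach to $v$ a \emph{pendant} vertex, joined to it by $k$ edges in each direction.
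\end{enumerate}
\end{lemma}
\begin{proof}
The cycles through $v$ are those of $w\circ\sigma_v$, which therefore has the Ewens law. This law is generated by letting the $i$-th letter start a new cycle with probability $\theta/(\theta+i-1)$, and otherwise inserting it after a uniform earlier letter. This gives (i), (iii) and the bound on $Y$. The $i$-th choice can be coupled with the one for $\theta=1$ except with probability $\theta/i$, and changing one choice changes at most three values.
\end{proof}

\begin{lemma}\label{lem:sampling}
Stop lines after $\beta^{0.01}$ steps, or on leaving a given set of vertices of degree at least $\beta^{0.9}$.
\begin{enumerate}
\item Given at most $\beta^{0.6}$ revealed pairs, the line from an unused edge is within $\beta^{-1/4}$ of a Markov line in total variation.
\item Let $E$ be a set of at most $\beta^{1.01}$ edges, and $F$ a function of a line with $|F|\le\beta^{0.01}$. Except with probability $e^{-\beta^c}$, the sum of $F$ over the lines starting in $E$ is within $\beta^{5/6}$ of its expectation for Markov lines.
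\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:ewens}(i), each step is within $C\beta^{-0.3}$ of uniform. For (ii), pad $E$ to size $\beta^{1.01}$ with elements on which $F=0$, and explore the lines of $\beta^{1/2}$ independent uniform elements. The sample mean is within $\beta^{-0.2}$ of the population mean by Hoeffding's inequality, and within $\beta^{-0.2}$ of the Markov mean by (i) and Azuma's inequality.
\end{proof}

The next lemma is the one that creates vertices.

\begin{lemma}\label{lem:layers}
Let $D\asymp\beta$ lines pass through $\ell$ layers of $m\le\beta^{1/1000}$ vertices each, with $(1+O(\beta^{-1/8}))D/m^2$ edges between any two vertices in consecutive layers. If $\ell\ge\ell(\theta)$, there is an event, determined by the bijections at these vertices and an independent variable, with the following properties. Given the event, the layers act as a single vertex of degree $D$. Under the $\theta$-law it has probability at least $1-\beta^{-400}$, whatever the rest of the routing.
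\end{lemma}
\begin{proof}
Let the bijections first be uniform. Colour each line by its vertex in the first layer, and let $X_i(a,x)$ count the lines of colour $a$ at the vertex $x$ of layer $i$. Let $X_i'$ be the same array for any other initial colouring with the same colour totals. Couple the two by matching equal colours at each vertex as far as possible, and put $\Xi_i=\|X_i-X_i'\|_1$. Since $\sum_x(X_i-X_i')(a,x)=0$,
\[
\E\Xi_{i+1}\le C\beta^{-1/8}\E\Xi_i+Cm^2(\E\Xi_i)^{1/2}.
\]
Thus $\E\Xi_i\le\beta^{1/100}$ for some absolute $i$.

The two arrays are joined by at most $\Xi_i$ exchanges of the colours of two lines. One exchange, involving a line at $x$, shifts a $2\times2$ submatrix of the next array by one unit. With high probability all entries of $X_i$ are of order $D/m^2$. Then the contribution of $x$ to this submatrix is, given its margins, hypergeometric with variance at least $cD/m^3$, so the shift changes its law by $O(m^{3/2}D^{-1/2})$. Hence the laws of $X_{i+1}$ and $X'_{i+1}$ are within $\beta^{-1/3}$. Given the last array, the composite bijection is uniform among those consistent with it. Averaging over $X'$, the composite is within $\beta^{-1/3}$ of uniform.

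Distances to the uniform law multiply under convolution, up to a factor $2$. Moreover, the convolution of two laws within $\delta$ of uniform is at least $1-2\delta$ times the uniform law. So for any $A$ and $\ell\ge\ell(A)$, the law of the composite is at least $1-\beta^{-A}$ times the uniform law. Thinning defines an event of probability $1-\beta^{-A}$ given which the composite is uniform. The weight $\theta^{\#\text{cycles}}$ depends only on the composite, so the first property follows.

It remains to show that under the $\theta$-law at most $C\log\beta$ cycles use the layers, except with probability $\beta^{-401}$, where $C$ does not depend on $\ell$. The failure probability is then at most $\theta^{C\log\beta}\beta^{-A}+\beta^{-401}$. Fix $v$ in the second layer. The cycles through $v$ are handled by Lemma~\ref{lem:ewens}(ii). Explore any other cycle from one of its edges leaving the second layer. By Lemma~\ref{lem:ewens}(i), each passage through the layers meets $v$ with probability at least $c/m$, and closes the cycle with probability at most $C/D$. So we may ignore cycles with more than $m\rho$ passages. For $s\le\rho$, the $s$-th factorial moment of the number of remaining cycles is at most
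\[
\Big(\sum_{j\ge1}\tfrac Cj(1-\tfrac cm)^{j-1}\Big)^s\le(C\log\beta)^s .
\]
Take $s$ of order $\log\beta$.
\end{proof}

\section{Forms and their block averages}\label{sec:forms}
The \emph{form} of a network is $\L(f,g)=\sum_ef(e^-)(g(e^-)-g(e^+))$. Suppose the vertices lie in $\Z^2$, and let $n(x,y)$ count the edges from $x$ to $y$. For a dual point $p$ put $f_p=\mathbf 1_{x_1>p_1}$, $g_p=\mathbf 1_{x_2>p_2}$ and $\psi(p)=\L(f_p,g_p)$. Let $P_{xy}$ be the lattice path from $x$ to $y$ that moves first vertically and then horizontally. The current $\sum n(x,y)P_{xy}$ is closed and has winding number $-\psi$. Therefore, with the midpoint rule for integrals,
\begin{equation}\label{eq:form}
\L(f,g)=\sum_{x,y}n(x,y)\int_{P_{xy}}(f-f(x))\,dg+\sum_p\psi(p)\oint_{\partial p}f\,dg .
\end{equation}
The right-hand side involves only gradients, and defines a form for any real \emph{data} $\c=(n,\psi)$. Conversely, a form in the gradients with exponentially decaying kernel has data $n(x,y)=-\L(\delta_x,\delta_y)$ and $\psi(p)=\L(f_p,g_p)$, and satisfies \eqref{eq:form}. Such data are \emph{compatible}: the difference of $\psi$ across a lattice edge is, up to sign, the net current of the paths $P_{xy}$ along it. Put
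\[
|\c|(x)=|\psi(x+(\tfrac12,\tfrac12))|+\sum_{y\ne x}e^{\alpha|x-y|}\big(|n(x,y)|+|n(y,x)|\big),\qquad[f]_x=\sum_be^{-\alpha|b-x|/4}|\nabla_bf| .
\]
Then $|\L(f,g)|\le C\sum_x|\c|(x)[f]_x[g]_x$. To \emph{eliminate} vertices means to take the Schur complement of the form.

Let $Q$ average over blocks $B_w$ of side $\Lambda$. Define a form on the lattice of blocks by $T_{\Lambda,r}(\L)=(Q\L^{-1}Q^*+r)^{-1}$. Precisely, $T_{\Lambda,r}(\L)(f,g)$ is the stationary value of
\begin{equation}\label{eq:T}
\L(U,V)+r^{-1}\langle f-QU,\,g-QV\rangle ,
\end{equation}
attained at $U=H^\dagger f$ and $V=Hg$. We have $T_{\Lambda',r'}\circ T_{\Lambda,r}=T_{\Lambda\Lambda',\,r'+r/\Lambda'^2}$.

\begin{lemma}\label{lem:pde}
Let $\c^\flat$ be the data of a symmetric translation-invariant form with exponential tails, whose symbol is of order $|k|^2$ and is $(1+o(1))|k|^2$ at $0$. Let $r$ range over a compact subset of $(0,\infty)$. There is $\gamma>0$ such that the following hold for $\alpha\ll\gamma$, for large $\Lambda$, and for all data with $\sup|\c-\c^\flat|$ sufficiently small.
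\begin{enumerate}
\item If $g$ is one of $\delta_y,f_p,g_p$, then $\sum_{x\in B_w}[Hg]_x^4\le C\Lambda^{-2}e^{-4\gamma\operatorname{dist}(w,\operatorname{supp}\nabla g)}$, and likewise for $H^\dagger$.
\item $|T_{\Lambda,r}(\c_1)-T_{\Lambda,r}(\c_2)|(w)\le C\big\||\c_1-\c_2|\big\|_w$, where
\[
\|h\|_w=\sum_{w'}e^{-\gamma|w-w'|/4}\Big(\Lambda^{-2}\sum_{x\in B_{w'}}h(x)^2\Big)^{1/2}.
\]
\item Let $n\ge0$ be compatible with $\psi$ and let $\kappa\asymp\Lambda^{-2}$. Then $(\L+\kappa)^{-1}(x,y)\ge c$ for $|x-y|\le\Lambda$, with $c$ depending only on $\kappa\Lambda^2$. The associated walk, killed at rate $\kappa$, dies before moving distance $C\Lambda$ with probability at least $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use the norms $\|u\|_q=\|\nabla u\|_{\ell^q}+\Lambda^{-1}\|u\|_{\ell^q}$. Replacing $\c^\flat$ by $\c$, and conjugating by the exponential of a $\gamma/\Lambda$-Lipschitz function, change the form by a small multiple of $\|\cdot\|_q\|\cdot\|_{q'}$. For $q=2$ the form \eqref{eq:T} is coercive, by the Poincar\'e inequality in blocks. After subtracting from $Hg$ a smooth interpolation of $g$, the Lax--Milgram lemma gives a weighted bound in $\|\cdot\|_2$. By the Marcinkiewicz multiplier theorem, $(\L^\flat+\Lambda^{-2})^{-1}$ is bounded from the dual of $\|\cdot\|_{4/3}$ to $\|\cdot\|_4$, uniformly in $\Lambda$. By a Neumann series so is the perturbed, conjugated operator. Move the block term to the right-hand side and use the Sobolev inequality to obtain (i). Part (ii) follows from H\"older's inequality and the identity
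\[
(T(\c_1)-T(\c_2))(f,g)=(\L_1-\L_2)(H_1^\dagger f,H_2g).
\]
For (iii), write $G_\kappa=(\L+\kappa)^{-1}$. The same bound and Morrey's inequality show that $\kappa G_\kappa$ is close to $\kappa G^\flat_\kappa$ as a map from $\ell^2$ to $\ell^\infty$, and from $\ell^1$ to $\ell^2$, in normalized and exponentially weighted norms. So $G_\kappa\ge\kappa G_{2\kappa}^2$, and the last kernel is close to its Brownian limit. For the last claim, apply optional stopping to $\kappa G_\kappa\mathbf 1_{B}$, with $B$ the square of radius $\Lambda$ around the starting point.
\end{proof}

\subsection{The ideal step}\label{sec:ideal}
Let $a_0=c_1^{\ell+1}$ and $r=1+1/a_0$. The following operations on real-valued networks compose to $T_{\lambda,r}$.
\begin{itemize}[leftmargin=*]
\item Attach to each site a pendant, by $\lambda^{-2}$ edges in each direction, and eliminate the sites. This adds $\lambda^2$ to the diagonal of the Green function.
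\item In each block of side $\lambda$, remove $a_0\lambda^{-4}$ edges between every ordered pair of pendants. Join a new vertex, the \emph{star}, to each of these pendants by $a_0\lambda^{-2}$ edges in each direction. Eliminating the star would undo this operation.
\item Eliminate the pendants.
\end{itemize}
Let $r^*=r/(1-\lambda^{-2})$, and let $\varphi$ be the Fourier transform of the indicator of the unit square. The form $\L^*$ with symbol
\begin{equation}\label{eq:fixed}
\Big(r^*+\sum_{l\in\Z^2}\frac{|\varphi(k+2\pi l)|^2}{|k+2\pi l|^2}\Big)^{-1}
\end{equation}
is the block average of the continuum Laplacian, so it is fixed by $T_{\lambda,r}$. It satisfies the assumptions of Lemma~\ref{lem:pde} uniformly in $\lambda$. Its data $\c^*$ have $\psi^*=0$ by reflection symmetry. They also have $n^*\ge0$, because $\L^*$ arises in Section~\ref{sec:initial} as a limit of networks.

Let $\mathfrak a(x)=\frac1{2\pi}\log|x|_2+\text{const}+o(1)$ be the potential kernel of $\L^*$. The fundamental solution $G=-\mathfrak a$ extends to the pendants and stars of the ideal step. On the stars it is again a fundamental solution of $\L^*$. Comparing the asymptotics at infinity gives
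\begin{equation}\label{eq:anomaly}
G(w,w')=-\mathfrak a(w-w')-\frac{\log\lambda}{2\pi}.
\end{equation}

\section{The renormalization scheme}\label{sec:scheme}
Put $s_t=s_0\lambda^t$ and $K_t=\beta-\frac{\theta\log\lambda}{2\pi}t$. We consider only levels $t$ with $K_t\ge\epsilon_0\beta$, and work in a planar square inside the torus. The network $\N_t$ has at most one vertex, of degree at most $K_{t-1}$ (with $K_{-1}=\beta$), in each cell of side $s_t$. We identify cells with sites of $\Z^2$. The network is obtained by revealing part of the clocks and of some auxiliary local randomness. Given what was revealed, its routing has the $\theta$-law and determines how the revealed pieces of the loops are joined.

Each edge carries a lattice curve from its tail to its head, and we keep a list of \emph{discarded} closed currents. Curves and discarded currents are called \emph{objects}. Curves are concatenated with their edges, and a line that closes is discarded. Every ring moves two particles in opposite directions, so the loops carry zero total current. We keep the sum of all objects equal to zero. The edge that contains the origin at time $0$ is \emph{tagged}.

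An object is \emph{small} at level $t$ if its diameter is at most $\rho s_t$, and \emph{large} otherwise. The data $\c_t$ consist of the edge counts and of
\[
\psi(p)=\sum_{e\text{ small}}\int_e(f_p-f_p(e^-))\,dg_p+\sum_{\gamma\text{ small, discarded}}\oint_\gamma f_p\,dg_p .
\]
Without the restriction to small objects this equals $\L(f_p,g_p)$. The restriction makes $\psi$ local. Away from large objects the data are compatible, and \eqref{eq:form} represents the form of $\N_t$. Resolving a set of vertices increases $\psi(p)$ by
\begin{equation}\label{eq:splice}
\sum_e\big(f_p(e^+)-f_p(e^-)\big)\big(g_p(\text{end of the line from }e)-g_p(e^+)\big),
\end{equation}
where a line that closes is assigned one of its vertices as its end. Define
\[
\dev_t(x)=K_t^{-1}|\c_t-K_t\c^*|(x),
\]
and set $\dev_t(x)=\infty$ if a large object meets the cell $x$. To \emph{patch} the data on a set of sites is to replace the values involving those sites by those of $K_t\c^*$.

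\subsection{The step} Let $k=K_t/\lambda^2$. We pass from $\N_t$ to $\N_{t+1}$ as follows.
\begin{enumerate}[label=(\alph*)]
\item Attach to each vertex $\ell+1$ pendants, of types $0,\dots,\ell$, each by $k$ edges in each direction.
\item Resolve the vertices of $\N_t$.
\item Call an edge eligible if it is untagged and has diameter at most $\rho s_{t+1}/10$. In each block $B$ choose a largest set $B^\circ\subseteq B$ such that for all $x,y\in B^\circ$ and all $i$ modulo $\ell+1$, at least $c_1k/\lambda^2$ eligible edges lead from the type $i$ pendant of $x$ to the type $i+1$ pendant of $y$. Declare exactly that many of them open.

Select the lines that run through the types $0,1,\dots,\ell,0$ along open edges. Reveal the set of edges they use, and the routing of all other lines at the types $1,\dots,\ell$. The selected lines now form layers. Suppose that $|B^\circ|\ge\lambda^2/2$, that Lemma~\ref{lem:layers} applies, and that its event occurs. Then replace the layers by a \emph{star} at the centre of $B$, joined by straight curves to the type $0$ pendants, and discard the difference of the old and new curves. Otherwise resolve the layers. Call the result $\N^+$.
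\item Resolve the type $0$ pendants.
\end{enumerate}
All rules are local, so $\dev_t(x)$ depends only on the randomness within distance $\Gamma s_t/3$ of $x$. A bound holds \emph{uniformly} if it holds given any values of the randomness beyond distance $\Gamma s_t$. Such conditioning only fixes a part of the routing far from $x$.

Let $\eta_t=\eta_0e^{Mt/\beta}$, and let $\bar\eta\le\eta_0e^{CM}$ be the largest of these numbers. By the choice of $\eta_0$ we can make $\bar\eta$ as small as we wish.

\begin{thm}\label{thm:flow}
For all $n$ and $x$, $\ \P(\dev_n(x)>\eta_n)\le\beta^{-100}$ uniformly.
\end{thm}

The proof relies on three propositions. The first one starts the scheme.

\begin{prop}\label{prop:initial}
There is a network $\N_0$, with $s_0\le\beta$, such that $\dev_0(x)=o(1)$ with high probability, uniformly. With probability $1-o(1)$ it has a tagged edge.
\end{prop}

The second is a law of large numbers for one step, in the presence of a defect $Z$.

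\begin{prop}\label{prop:step}
Let $W$ be a square of level $t$ sites of radius at most $\beta$. Let $W'$ consist of the level $t+1$ sites at distance at least $\rho$ inside $W$. Assume one of the following:
\begin{itemize}[leftmargin=*]
\item $\dev_t\le\eta_*$ on $W$. In this case set $Z=Z'=\emptyset$.
\item $\dev_t\le\lambda^{-100}$ on $W\setminus Z$, for a square $Z$ of radius $z$. In this case let $Z'$ be the concentric square of level $t+1$ sites of radius $z'=(z/\lambda+1)\log^2\lambda$, and measure $|w|$ from its centre.
\end{itemize}
Let $\tilde\c_t$ be patched on $Z\cup W^c$. Given $\N_t$, with high probability:
\begin{enumerate}
\item Large objects of level $t+1$ meet $W'$ only in $Z'$, and not at all if $z'\le\rho/2$.
\item For $w\in W'\setminus Z'$, $\ |\c_{t+1}-T_{\lambda,r/K_t}(\tilde\c_t)|(w)\le K_t\big(\beta^{-c}+\lambda^Ce^{-c|w|}\mathbf 1_{Z\ne\emptyset}\big)$.
\item If $Z\neq\emptyset$ and $z\le2\log^2\lambda$, then $\dev_{t+1}\le\eta_*$ on $W'$.
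\end{enumerate}
\end{prop}

The third accounts for the drift. Write $T^i$ for the $i$-th iterate of $T_{\lambda,r/K_n}$.

\begin{prop}\label{prop:loop}
Let $n>J$ and assume Theorem~\ref{thm:flow} up to level $n-J$. Let $\tilde\c_{n-J}$ be patched where $\dev_{n-J}>\eta_{n-J}$, and beyond distance $\Gamma s_n/2$ from $x$. Then, uniformly, with probability at least $1-\beta^{-150}$,
\[
|T^J(\tilde\c_{n-J})-K_n\c^*|(x)\le\tfrac12\eta_nK_n .
\]
\end{prop}

We first deduce Theorem~\ref{thm:flow} and the main theorems from these propositions.

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
We use induction on $n$. Suppose $n>J$, and consider the level $n-J$ sites within distance $\Gamma s_n/2$ of $x$. Except with probability $\beta^{-199}$, no two of them at distance more than $2\Gamma$ both have $\dev>\eta_{n-J}$. So $\dev\le\bar\eta$ outside one square $Z_0$ of radius $z_0=3\Gamma$.

Index the last $J$ levels by $i=0,\dots,J$ and divide all data by $K_n$. The variation of $K_t$ over these levels is negligible. We shrink the window by $2\rho$ at each step, so that by Lemma~\ref{lem:pde}(ii) its boundary has a negligible effect. Put $z_{i+1}=(z_i/\lambda+1)\log^2\lambda$, and let $i_1\le J/2$ be the first index with $z_{i_1}\le2\log^2\lambda$. Let $\tilde\c_i$ be patched on the corresponding square $Z_i$ for $i\le i_1$, and unpatched inside the window afterwards.

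Suppose Proposition~\ref{prop:step} has applied up to level $i$. For $u\le\min(i,i_1+1)$, the error $\tilde\c_u-T(\tilde\c_{u-1})$ is $O(1)$ on $Z_u$. Elsewhere it is $O(\beta^{-c})$ plus a term of $\ell^2$ norm at most $\lambda^{-200}$. For larger $u$ it is $O(\beta^{-c})$. Telescope with the maps $T^{i-u}$ and use Lemma~\ref{lem:pde}(ii). Since $\lambda^{u-i}z_u\le z_i(\log\lambda)^{2(u-i)}$, we get:
\begin{itemize}[leftmargin=*]
\item For $i\le i_1$ and $w\notin Z_i$, $\ \dev(w)\le C\bar\eta+C\lambda^{-200}+Cz_ie^{-c|w|}\le\lambda^{-100}$.
\item For $i=i_1+1$, $\ \dev\le\eta_*$ by Proposition~\ref{prop:step}(iii).
\item For $i>i_1+1$, $\ \dev\le C\bar\eta+C\lambda^{i_1+1-i}\log^2\lambda\le\eta_*$.
\end{itemize}
So the proposition applies at every step. At $i=J$ the same sum gives $|\c_n-T^J(\tilde\c_0)|(x)=o(1)$. Changing the patch inside $Z_0$ costs $O(\Gamma\lambda^{-J})=o(1)$, and Proposition~\ref{prop:loop} finishes the proof. If $n\le J$, we run the same argument from level $0$ with no defect, by Proposition~\ref{prop:initial}.
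\end{proof}

\subsection{Proof of the main theorems}
\begin{prop}\label{prop:diam}
For $0<a<2\pi/\theta$ we have $\P_\theta(D_1>e^{a\beta})\to1-\frac{\theta a}{2\pi}$. This holds uniformly given the clocks beyond distance $\beta e^{a\beta}$ from the origin.
\end{prop}
\begin{proof}
Choose $\epsilon_0<1-\frac{\theta a}{2\pi}$. With probability $1-o(1)$, at every level we have $\dev_t\le\eta_t$ within distance $\rho^3$ of the origin, and $\N^+$ is there within $O(\eta_t)+o(1)$ of its ideal value (Section~\ref{sec:step}).

Let $x$ and $y$ be the tail and head of the tagged edge of $\N_t$. Follow its line from $y$ until it reaches a type $0$ pendant. At each visit to $x$ it closes with probability $\theta/(d-1+\theta)$, by Lemma~\ref{lem:ewens}(i), where $d$ is the remaining degree. By Lemma~\ref{lem:sampling}(i) it therefore closes with probability
\[
\frac\theta{K_t}\big(G^{\rm kill}(y,x)+O(\eta_t)+o(1)\big),
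\]
where $G^{\rm kill}$ is the Green function of the ideal network killed at the pendants. If it does not close, its new head $y'$ and tail $x'$ are asymptotically the ends of independent Markov lines. For the ideal network, $G(y,x)=G^{\rm kill}(y,x)+\E G(y',x')$. The tagged edge is never selected in (c), and the same reasoning applies to (d).

Let $X_t$ be the displacement of the tagged edge of $\N_t$. Adding the two contributions and using \eqref{eq:anomaly}, the tagged edge is discarded during the step with probability
\[
\frac\theta{K_t}\Big(\frac{\log\lambda}{2\pi}-\mathfrak a(X_t)+\E\,\mathfrak a(X_{t+1})+O(\eta_t)+o(1)\Big).
\]
Let $A_t$ be the event that $\N_t$ has a tagged edge. By the definition of $K_t$, the variable
\[
\mathbf 1_{A_t}K_t^{-1}\big(1+\theta\,\mathfrak a(X_t)/K_t\big)
\]
has drift $(O(\bar\eta)+o(1))\beta^{-2}$. There are $O(\beta)$ levels and $|X_t|\le\rho$. Hence
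\[
\P(A_t)=K_t/\beta+O(\bar\eta)+o(1).
\]

The pieces hidden in a star of level $u$ lie within $C\rho s_u$ of it. So if $A_t$ fails, then $D_1\le C\rho s_t$, except with probability $o(1)$. In the other direction, a loop that passes through a vertex visits its cell, by descending through the levels. At each step $|X_u|\ge2$ has conditional probability at least $c$. So $A_t$ implies $D_1\ge s_{t-J}$, except with probability $o(1)$. Choose $t$ with $\log s_t=a\beta+O(\log\beta)$ in both bounds, and let $\bar\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
The statement on $D_1$ follows from Proposition~\ref{prop:diam}, and $L_1\le(D_1+1)^2$. For the converse bound consider one cell of level $t$. With probability $1-o(1)$, every loop of diameter at least $\beta s_t$ that meets the cell contains a small edge of $\N_t$ within $C\rho$ cells. There are at most $C\rho^2\beta$ such edges. So at most $C\rho^2s_t^2/\beta$ sites of the cell lie on such loops with cycle length below $s_t^2/\beta^2$. By translation invariance,
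\[
\P_\theta(D_1\ge\beta s_t,\ L_1<s_t^2/\beta^2)\to0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:magnet}]
By \eqref{eq:toth}, $\chi=\frac\beta4\E_2L_1$. Also $\xi^2\ge c\chi/\beta$, since the correlations lie in $[0,\frac14]$. This gives (ii).

Let $\mu=\max(1-\frac a{2\pi},0)$ and $p(h)=N^{-2}\log(Z(\beta,h)/Z(\beta,0))$, and let $h\asymp e^{-a\beta}$. By \eqref{eq:toth}, Jensen's inequality and Theorem~\ref{thm:cycles},
\[
p(h)\ge\E_2\big[L_1^{-1}\log\cosh(\beta hL_1/2)\big]\ge\tfrac{\beta h}2(\mu-o(1)).
\]
Let $R=e^{(\min(a/2,\pi)-\delta)\beta}$, and let $I_x$ indicate that the loop of $x$ has diameter more than $R$. The other loops have length $o(1/\beta h)$, so
\[
p(h)\le o(\beta h)+N^{-2}\log\E_2\exp\Big(\tfrac{\beta h}2\sum_xI_x\Big).
\]
Split the sites into $q\le C\beta^2R^2$ classes with mutual distances above $3\beta R$, and apply H\"older's inequality. Within a class, each $I_x$ has conditional mean at most $\mu+C\delta$ given the others, by Proposition~\ref{prop:diam}. Since $q\beta h\to0$, we get $p(h)\le\frac{\beta h}2(\mu+C\delta+o(1))$. Thus $p(h)=\frac{\beta h}2(\mu+o(1))$. Now $m=p'/\beta$ and $p$ is convex, so (i) follows by comparing $h/2$, $h$ and $2h$.
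\end{proof}

\section{A single step}\label{sec:step}
In this section we prove Proposition~\ref{prop:step}. Unless stated otherwise, distances are in units of $s_{t+1}$. The \emph{range} of a line is the diameter of the set of level $t$ vertices that it visits. If $Z\ne\emptyset$, let $Z^+$ be the square of radius $z'/4$ concentric with $Z'$.

\subsection{Tails}
Consider operation (b), and stop lines at $Z$. From any vertex, a Markov line reaches a pendant or $Z$, within $C\lambda^2$ steps and before moving distance $C$, with probability at least $c$. When $Z=\emptyset$ this is Lemma~\ref{lem:pde}(iii). Otherwise we couple the line with the one for $\c^*$, at a cost $\lambda^{-90}$.

By Lemma~\ref{lem:sampling}(i) the same is true for the actual line. Divide it into such rounds. A round moves it by at most $C$ plus one edge. That edge has length at most $C\log\beta/(\alpha\lambda)$, and under the Markov law it is longer than $u$ with probability at most $C\lambda^2e^{-\alpha\lambda u}$. So the displacement in a round has a bounded exponential moment, and the range has an exponential tail. In particular, with high probability all ranges are $O(\log\beta)$. By Lemma~\ref{lem:sampling}(ii), for some $c>0$ the sum of $e^{c\cdot\text{range}}$ over the lines at each pendant outside $Z$ is at most $Ck$.

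By Lemma~\ref{lem:sampling}(ii), the number of edges between given pendants of $x$ and $y$ is
\[
k^2\big(\L+(\ell+1)k\big)^{-1}(x,y)+O(\beta^{5/6}),
\]
up to the lines stopped at $Z$. We choose $c_1$ by Lemma~\ref{lem:pde}(iii), so that this is at least $2c_1k/\lambda^2$ within a block. Then $B^\circ=B$ for all blocks outside $Z^+$. In each pendant a fraction $c_1$ of the edges is open, equally divided among the targets. Another application of Lemma~\ref{lem:sampling}(ii) shows that the selected lines number $a_0K_t+O(\beta^{5/6})$ and are evenly spread. So Lemma~\ref{lem:layers} applies, and a star is created with high probability.

In operation (d), a line outside $Z^+$ enters a star at each step with probability at least $a_0/2$. Repeating the argument with rounds, a line stopped at $Z^+$ has range above $u$ with probability at most $Ce^{-cu}$, apart from its first edge. We choose $\alpha$ so small compared to these rates that $e^{\alpha\cdot\text{range}}\le\beta^{0.01}$ for all such lines, with high probability.

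A new object is a chain of such lines and of passages through $Z^+$, and the old curves add at most $2(\rho+z)/\lambda$ to its diameter. This proves (i).

\subsection{The law of large numbers}
Let $Z=\emptyset$. Apply Lemma~\ref{lem:sampling}(ii), in (b) and in (d), to the endpoints of the lines and to the sum \eqref{eq:splice}. Lines that close are negligible by Lemma~\ref{lem:sampling}(i). Operation (c) does not change $\psi$ at the corners of the blocks. Markov expectations are Schur complements, so the result is the ideal step of Section~\ref{sec:ideal}, up to $O(\beta^{1-c})$. This proves (ii) in this case, and the corresponding statement for $\N^+$.

If $Z\ne\emptyset$, cut the lines at their visits to $Z^+$. At most $K_t(\lambda z)^C$ pieces begin or end there. A line through $Z^+$ affects the edges at $w\notin Z'$, or the sum \eqref{eq:splice} at $w$, only if one of these pieces has range at least $c|w|$. By the tail bounds and H\"older's inequality, such lines contribute at most $K_t\lambda^Ce^{-c|w|}$ to $|\cdot|(w)$. Outside $Z^+$, the harmonic functions for $\tilde\c_t$ satisfy the equations of the actual Markov line up to exponentially small errors. They decay as in Lemma~\ref{lem:pde}(i). Optional stopping at $Z^+$ now gives (ii).

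\subsection{Healing}
Let $z\le2\log^2\lambda$. The capacity of $Z$ for the killed walk of $\c^*$ is $O(1/\log\lambda)$. So in (b) only $O(K_t/\log\lambda)$ lines from pendants meet $Z$. At distance at least $(\log\lambda)^{-1/2}$ from $Z$, killing on $Z$ changes the Green function by $O((\log\log\lambda)^2/\log\lambda)$. Hence the sets $B^\circ$ miss $O(\lambda^2/\log\lambda)$ sites in total, and all stars are created.

It follows that $\N^+$ differs from its ideal value in $O(K_t/\log\lambda)$ edges, apart from a background error $\lambda^{-80}K_t$ per block. From any pendant, a positive fraction of the edges meet $Z$, enter a star, or lead to some $B^\circ$. So the tail bound for (d) now holds for lines stopped only at $Z$. The exceptional edges thus affect $O(K_t/\log\lambda)$ edges of $\N_{t+1}$. Over those edges, the sum of $e^{c|e|}$ is at most $K_t\log^C\lambda$, because $O(K_tz^2)$ pieces leave $Z$. Since $\alpha\ll c/C$, H\"older's inequality bounds the sum of $e^{2\alpha|e|}$ over them by $K_t(\log\lambda)^{-1/2}$.

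This controls the edge counts. By (ii) and Lemma~\ref{lem:pde}(ii), $|\psi|\le C\lambda^{-100}K_t$ outside $Z'$, and compatibility extends the bound into $Z'$ at a cost $CK_t(\log\lambda)^{-1/2}$. Thus $\dev_{t+1}\le C(\log\lambda)^{-1/2}\le\eta_*$. \qed

\section{The one-loop correction}\label{sec:loop}
In this section we prove Proposition~\ref{prop:loop}. Constants may now depend on $\lambda$. Take $x=0$, and let $(f,g)$ be one of $(\delta_0,\delta_y)$, $(\delta_y,\delta_0)$ and $(f_p,g_p)$. For $t\le n-J$ let $\Lambda=\lambda^{n-t}$, define $\tilde\c_t$ as in the proposition, and put
\[
F_t(\c)=T_{\Lambda,r^*/K_n}(\c)(f,g).
\]
By Lemma~\ref{lem:pde}, all errors below carry a factor $e^{-c|y|}$ with $c\gg\alpha$, which we suppress. We will estimate $F_{t+1}(\tilde\c_{t+1})-F_t(\tilde\c_t)$.

\subsection{Sweeps}
Let $\N^\circ$ be obtained from $\N^+$ by resolving the stars. By Lemma~\ref{lem:ewens}(iii), it is also obtained from $\N_t$ by attaching only the type $0$ pendants and resolving the old vertices. So the step consists of three \emph{sweeps}, one of them taken backwards:
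\[
\N_t\longrightarrow\N^\circ\longleftarrow\N^+\longrightarrow\N_{t+1}.
\]
In each sweep one class of vertices is resolved, block by block in lexicographic order. We study each sweep in its own filtration.

The initial network of a sweep consists of a copy of $\Z^2$ and of satellites, which are pendants or stars. Its form is a form on $\Z^2$ plus the terms $\deg(v)(U(v)-\bar U)(V(v)-\bar V)$. Here $v$ is a satellite, and the bars denote averages over its in-neighbours and out-neighbours. Patch these data wherever they deviate from their ideal values by more than $C\eta_tK_t$. The satellite terms are masses for the variables $V(v)-\bar V$, which we count among the gradients. So Lemma~\ref{lem:pde} applies to the patched form, with the ideal form as $\c^\flat$ and a smaller weight in place of $\alpha$.

Let $F$ be the stationary value of \eqref{eq:T}, with $Q$ averaging over the class that survives the sweep. Let $U,V$ be the stationary pair and $\G$ the Green operator of this problem. Letting $Q$ act on another class changes $F$ by $O(\beta/\Lambda)$, since it only redistributes the averages inside blocks of side $\lambda$.

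Consider a vertex $v$ at the moment it is resolved. Delete its self-loops, and let $d$ be the remaining degree. For in-edges $a$ and out-edges $c$, let $\hat U(a)$ and $\hat V(c)$ be $U(a^-)$ and $V(c^+)$ minus their means. Resolving $v$ amounts to eliminating it and adding the form
\[
\delta_v(U,V)=-\sum_a\hat U(a)\hat V(\sigma_va).
\]
This form involves only vertices that are still present. So the result of the sweep is the Schur complement of the initial form plus $\sum_v\delta_v$. Define
\[
b_v(U,V)=\frac1d\sum_{a,c}\hat U(a)\,\G(c^+,a^-)\,\hat V(c),
\]
and let $b_v^*$ be the same expression for the ideal sweep, with the kernel $G$ of Section~\ref{sec:ideal}.

Call $v$ \emph{active} if the following hold within distance $\rho^2$ of it, at that moment.
\begin{itemize}[leftmargin=*]
\item Nothing is patched, and all edges have length at most $\rho$.
\item The edge counts at the remaining vertices are within $\beta^{6/7}$ of their Markov expectations, in an exponentially weighted norm.
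\item For each vertex already resolved, the numbers of lines it sent between given neighbours are within $\beta^{0.55}$ of their uniform means.
\end{itemize}
From now on we set $\delta_v=0$ unless $v$ is active and itself satisfies the last condition. Then $\sum_v\delta_v$ has norm at most $\beta^{0.6}$ as a form in the gradients.

Call a site \emph{irregular} if within distance $\rho^3$ of it there is an inactive vertex of some sweep, a patched site of level $t$ or $t+1$, or a failure of one of the high probability events above. At all other sites, the actual data after a sweep agree with those of the Schur complement of the patched form plus $\sum_v\delta_v$, up to $\beta^{-10}$. This is because the lines there are short and Schur complements are exponentially local.

By the hypothesis, Section~\ref{sec:step} and Lemmas~\ref{lem:ewens} and~\ref{lem:sampling}, a site in the window is irregular with probability at most $\beta^{-90}$, uniformly. Split the sites into $C\Gamma^2$ sparse classes and compare with binomial variables. Except with probability $\beta^{-200}$, at all levels the indicator of the irregular sites satisfies
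\begin{equation}\label{eq:irr}
\|\mathbf 1_{\rm irr}\|_0\le\Gamma^C\Lambda^{-1/2}+\beta^{-5}.
\end{equation}

\begin{lemma}\label{lem:drift}
For an active $v$, given the past of the sweep and up to errors $o(1)[U]_v[V]_v$,
\[
\E\,\delta_v(U,V)=-(\theta-1)b_v,\qquad\E\,\delta_v(U,\G\delta_vV)=b_v .
\]
Moreover $b_v=b_v^*+(O(\eta_t)+o(1))[U]_v[V]_v$.
\end{lemma}
\begin{proof}
For a uniform bijection the second expectation equals $\frac d{d-1}b_v$, by direct computation. By Lemma~\ref{lem:ewens}(ii), $\sigma_v$ differs from a uniform bijection in at most $\rho$ places, with high probability. This changes the expression by $O(\beta^{-0.3})[U]_v[V]_v$.

By Lemma~\ref{lem:ewens}(i),
\[
\E\,\delta_v(U,V)=-\frac{\theta-1}{d-1+\theta}\sum_c\hat V(c)\,\E\,\hat U(w(c)).
\]
The edge lengths have exponential moments, so we may truncate $\hat U$ and $\hat V$ to a bounded neighbourhood of $v$. Fix a large $R$. We claim that a Markov line from $v$ leaves the square of radius $R$ before returning with probability $O(1/\log R)$. Let $h$ be the probability of reaching $v$ before leaving, and $\zeta$ a logarithmic cutoff. Near $v$ the current form $\L$ is a Schur complement of a bounded and coercive form. Hence the escaping flux satisfies
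\[
\L(h,h)=\L(\zeta,h)\le C(\beta/\log R)^{1/2}\L(h,h)^{1/2},
\]
which proves the claim. By Lemma~\ref{lem:sampling}(i) and Cauchy--Schwarz, we may therefore compute $\E\,\hat U(w(c))$ for a Markov line stopped on leaving the square.

Let $\phi=\G\sum_a\hat U(a)\delta_{a^-}$. Its gradient is bounded in $\ell^2$. Take the value of $\phi$ at the position of the line, and add $\hat U(a)$ once the line enters $v$ through $a$. This is a martingale, up to errors coming from the block term and from the earlier $\delta_{v'}$, which are $o(1)$ for fixed $R$. An excursion from $v$ uses any given edge at most $1/d$ times on average. So the martingale is bounded in $L^2$, and the exit event contributes $O((\log R)^{-1/2})$. Optional stopping lets us replace $\E\,\hat U(w(c))$ by $\phi(c^+)-\phi(v)$. Since $\sum_c\hat V(c)\phi(c^+)=d\,b_v$, the first formula follows by letting $R\to\infty$ after $\beta\to\infty$.

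For the last statement, the edges at $v$ are within $O(\eta_t)+o(1)$ of their ideal law, as Markov lines are stopped at a positive rate. By the resolvent identity, $\G$ is within relative error $O(\eta_t)$ of its ideal value on sources of zero sum. On such sources the ideal $\G$ converges to $G/K_t$ as $\Lambda\to\infty$.
\end{proof}

\begin{lemma}\label{lem:constant}
For affine $U$ and $V$, the sum of $b_v^*(U,V)$ over one block and over the three sweeps, with a minus sign for the backward sweep, is $\lambda^2\frac{\log\lambda}{2\pi}\nabla U\cdot\nabla V$.
\end{lemma}
\begin{proof}
The ideal networks are symmetric, so by polarization we may take $U=V$. Affine functions are harmonic on all of these networks. Consider
\[
\Phi=\tfrac12\sum_{x,y}n(x,y)G(x,y)(V(x)-V(y))^2 .
\]
Eliminate a vertex $v$, with $V(v)=0$ and $n_x=n(x,v)$. This removes from $\Phi$ the terms $\sum_xn_xG(x,v)V(x)^2$ and adds
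\[
\frac1{2d}\sum_{x,y}n_xn_yG(x,y)(V(x)-V(y))^2 .
\]
Since $G(x,\cdot)$ is harmonic at $v$, $\Phi$ decreases by exactly $b_v^*$. Pendant edges contribute nothing to $\Phi$, and boundary effects in a large square are negligible. So the required sum is the value of $\Phi$ per block before the step minus its value after. Both networks have the counts $n^*$, with $\frac12\sum_yn^*(0,y)(y\cdot e)^2=|e|_2^2$. The two values therefore differ only through the constant in \eqref{eq:anomaly}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:loop}}
In one sweep, expand $F$ to second order. Its increment is
\[
\sum_v\delta_v(U,V)-\sum_{v,v'}\delta_v(U,\G\delta_{v'}V)+O(\beta^{1.8-2}).
\]
Write $\delta_v$ as its conditional mean plus a martingale difference. The means have norm at most $\rho^C$, so the quadratic terms that contain one are $o(1)$. The rest of the expression is the sum of the expectations in Lemma~\ref{lem:drift} and a martingale.

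By Lemma~\ref{lem:pde}(i), the gradients of $U$ and $V$ are bounded in $\ell^2$ and are $O(\Lambda^{-1/2})$ in $\ell^\infty$. The second bound also holds for $\G$ applied to any partial sum of the $\delta_{v'}V$, and for the adjoint expression. So the squares of the martingale increments sum to at most $\beta^{1.3}/\Lambda$. By Azuma's inequality the martingale is $O(\beta^{0.7}\Lambda^{-1/4})$ with high probability.

The drift is $-(\theta-1)b_v-b_v=-\theta b_v$. At a cost $O(\eta_t)$ we replace $U,V$ by the ideal pair $U^*,V^*$, whose second differences are $O(1/\Lambda)$ in $\ell^2$. Irregular sites are handled by Lemma~\ref{lem:pde}(ii) and \eqref{eq:irr}. Adding the three sweeps and using Lemma~\ref{lem:constant},
\[
F_{t+1}(\tilde\c_{t+1})-F_t(\tilde\c_t)=-\frac{\theta\log\lambda}{2\pi}\L^*(U^*,V^*)+O(\eta_t)+o(1)+O(\beta\Gamma^C\Lambda^{-1/4}).
\]
The difference $F_{t+1}(K_{t+1}\c^*)-F_t(K_t\c^*)$ satisfies the same estimate, by the choice of $K_t$ and because $\L^*$ is a fixed point.

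Subtract and sum over $t<n-J$. The last error terms sum to $O(\beta\Gamma^C\lambda^{-J/4})=o(\beta)$. The deviation at level $0$ contributes $o(\beta)$ by Proposition~\ref{prop:initial}. Finally $\sum_{t<n}\eta_t\le\beta\eta_n/M$. The total is at most $C\beta\eta_n/M+o(\beta)$, which is below $\eta_nK_n/3$ for large $M$. As $F_{n-J}$ differs from $T^J$ by $O(\beta\lambda^{-2J})$, the proposition follows. \qed

\section{The initial network}\label{sec:initial}
It remains to find vertices of large degree inside the interchange process. A \emph{shuffle} of size $d$ in a space-time box is a choice of $d$ lines that run from its bottom to its top, with the following property under $\P_1$. Condition on the boundary clocks, on the sets of starting and ending points of these lines, and on the endpoints of all other lines through the box. Then the bijection given by the $d$ lines is uniform. The choice may use the clocks of the box and auxiliary randomness, and it may fail. Under $\P_\theta$, shuffles in disjoint boxes are the vertices of a network with the $\theta$-law. A shuffle can be restricted to a subset of its starting points by revealing the other lines.

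\subsection{Shuffles}
In this subsection all probabilities refer to $\P_1$.

\begin{lemma}\label{lem:base}
For large $L$, a box of side $L$ and duration $2L$ contains a shuffle of size $L^{1/6}$ with probability at least $\frac12$.
\end{lemma}
\begin{proof}
Condition on the boundary clocks. Let $\mu_s$ be the law of the bijection from the entry points before time $s$ to the exit points and the positions at time $s$. Its entropy is $O(L^2\log L)$ on average. It grows at rate at least $c\sum_e\|\mu_s-\tau_e\mu_s\|_{TV}^2$, where $\tau_e$ is the transposition of the edge $e$. The same holds backwards from time $2L$.

By averaging, there are a time $s\in[L/2,3L/2]$ and a central segment $S$ of $d=L^{1/6}$ sites for which the sum over $e\subset S$ has mean $O(d\log L/L)$, for both halves. A permutation of $S$ is a product of at most $d^2$ adjacent transpositions, and $d^{5/2}(\log L/L)^{1/2}\to0$. So each half is nearly uniform on its coset of $\operatorname{Sym}(S)$. The halves are independent. As in Lemma~\ref{lem:layers}, given the two cosets their product dominates $1-o(1)$ times the uniform law, and thinning gives a shuffle. With probability $1-o(1)$ its lines do not reach the sides of the box.
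\end{proof}

We use the following bound of Teyssier and Th\'evenin \cite{TT}, which refines \cite{LS}. If $\sigma\in S_D$ has at most $f\ge1$ fixed points, and $\chi$ is an irreducible character of degree $d_\chi$, then
\begin{equation}\label{eq:char}
|\chi(\sigma)|/d_\chi\le d_\chi^{\,(C-\frac12\log(D/f))/\log D}.
\end{equation}
We also use that $\sum_{d_\chi>1}d_\chi^{-2}\to0$ as $D\to\infty$ \cite{LiS}.

\begin{lemma}\label{lem:boost}
For every $\delta>0$ and large $T$, some box of side at most $\sqrt T$ and duration at most $T$ contains a shuffle of size $T^{1-\delta}$ with probability at least $\frac12$.
\end{lemma}
\begin{proof}
We work in a square $S$ of side $\sqrt T$. The construction lasts at most $T\log^2T$, and its lines stay within distance $\sqrt T\log^2T$. This suffices after renaming $T$. The concentration estimates below fail with probability at most $e^{-T^c}$.

\emph{Layers.} Let $L=T^{1/10}$ and $d=L^{1/6}/2$. Divide $S$ into cells of side $4L$, and place a box of Lemma~\ref{lem:base} uniformly at random in each. In this slice any given site enters a shuffle with probability at most $2d/L^2$, while the shuffles take in at least $c_2d|S|/L^2$ lines. Stack $c_3L^2/d$ slices, with $c_3\ll c_2$, and call a line fresh until it is used. At most $Cc_3|S|$ lines are ever used. So in each slice a positive fraction of the shuffles contain $d$ fresh lines. Restrict these shuffles to such lines and reveal everything else. We obtain a \emph{layer} of $m\asymp T/d$ disjoint shuffles of size $d$.

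Place layers one after another at time intervals $T$, and reveal the clocks between them. Let $p_j(x,y)$ be the probability that a Markov line from the shuffle $x$ meets a shuffle in each of the next $j$ layers, the last one being $y$. Given the past, $p_{j+1}(x,y)$ is a linear combination of negatively dependent indicators. Its weights are at most $\|p_j\|_\infty/d$, and its mean is of order $\|p_j(x,\cdot)\|_1/m$. Chernoff bounds give
\[
\|p_j(x,\cdot)\|_1\ge c^j,\qquad\|p_{j+1}\|_\infty\le C/m+d^{-1/2}\|p_j\|_\infty .
\]
Hence there is an absolute $j_0$ with $p_j\asymp1/m$ pointwise, for $j_0\le j\le2j_0+1$. Put $j_1=2j_0+1$. Every $j_1$-th layer is kept hidden, and the others serve as connections.

\emph{Connections.} Suppose at most $d/\log T$ lines start from each shuffle of a hidden layer. Explore them one by one up to the next hidden layer, in an order independent of their identity. Conditionally on the earlier lines, the next one goes from $x$ to $y$ with probability at least $p_{j_1}(x,y)(1-u_{xy})$. Here $u_{xy}$ is the probability that the Markov bridge from $x$ to $y$ meets a used edge.

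The bridge uses any given edge with probability at most $C/d$. As long as no shuffle is half used, each edge is used an expected $O(1/\log T)$ times, since $p_j$ has column sums at most $1$. By Freedman's inequality, no shuffle becomes half used and all $u_{xy}\le\frac12$. We may therefore accept the lines by thinning, so that each is accepted with the same probability $c$ and the accepted lines have independent uniform targets.

Start with $d/\log T$ lines per shuffle and repeat this for $2I$ hidden layers, where $I=\delta'\log T$ and $\delta'$ is small. Then $D\ge T^{1-\delta/2}$ lines survive, and $D/m\ge T^c$. Reveal the sets of edges they use, and all other lines. In each hidden layer the survivors are divided among the shuffles by an independent uniform colouring.

\emph{Mixing.} For an irreducible representation with character $\chi$, let $\Pi$ be the projection on the vectors fixed by the colour-preserving subgroup of one layer. By Schur's lemma, $\E\Pi=\phi_\chi\cdot\mathrm{Id}$, where $\phi_\chi=\E\chi(\sigma)/d_\chi$ and $\sigma$ is uniform in this subgroup. By Plancherel's formula, the expected chi-square distance to uniform after $I$ layers is $\sum_{\chi\ne1}d_\chi^2\phi_\chi^I$. The sign character contributes $0$.

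Fix a small $\nu>0$. The permutation $\sigma$ has at least $\nu D$ fixed points with probability at most $(em/\nu D)^{\nu D}\le d_\chi^{-c\nu}$. By \eqref{eq:char}, $\phi_\chi\le d_\chi^{-A/\log D}$, where $A\to\infty$ as $\nu\to0$. For $A\ge5/\delta'$ the sum tends to $0$. So both groups of $I$ layers are nearly uniform, and thinning their product gives a shuffle.
\end{proof}

\subsection{The effect of the weight}
Let $Y(S)$ be the number of loops meeting a square $S$. The number of other loops does not depend on the clocks in $S$. So for any event $E$ determined in $S$, and given any clocks outside $S$,
\begin{equation}\label{eq:tilt}
\P_\theta(E,\ Y(S)\le k)\le\theta^k\,\P_1(E).
\end{equation}

\begin{lemma}\label{lem:tilt}
Let $S$ have side $\beta^{1/2+\epsilon}$. Given any clocks beyond distance $C\beta^{1/2+\epsilon}$ from $S$, we have $\P_\theta(Y(S)>\beta^{20\epsilon})\le\beta^{-400}$.
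\end{lemma}
\begin{proof}
Under $\P_\theta$ the clocks are dominated by Poisson processes of rate $\theta$. Counting sites and boundary rings, $Y\le\beta^{1.6}$ for squares of side $C\beta^{1/2+\epsilon}$. Let $S^+$ be the $\beta^{1/2+\epsilon}$-neighbourhood of a square $S^-$, and let $\beta^{20\epsilon}\le k\le\beta^{1.6}$. We show that the bound $Y(S^+)\le k$ implies
\[
Y(S^-)\le3k\beta^{-\epsilon/2}+\beta^{8\epsilon}\sqrt k ,
\]
up to an event of superpolynomially small probability. Iterating $O(1/\epsilon)$ times proves the lemma. By \eqref{eq:tilt} we may neglect events of $\P_1$-probability at most $\exp(-k\beta^{\epsilon/4})$.

Let $T=\beta^{1-3\epsilon}/\sqrt k$. A \emph{comb} consists of $\beta^{2\epsilon}$ time slices at spacing $\beta^{1-2\epsilon}$, each filled with well separated boxes from Lemma~\ref{lem:boost}, with $\delta=\epsilon$. There are $\sqrt k\beta^\epsilon$ disjoint combs. Call a comb good if in each slice, in each square of side $\beta^{1/2-\epsilon}$ in $S^+$, at least a quarter of the boxes contain shuffles. A comb is bad with probability at most $\exp(-c\sqrt k\beta^\epsilon)$, independently of the others. So we may assume that some comb is good.

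Given a good comb, a line stays in $S^+$ for the whole time $\beta$ and avoids the shuffles of the comb with probability at most $\exp(-c\beta^\epsilon)$. The expected number of crossings of $S^+\setminus S^-$ is also at most $\exp(-c\beta^\epsilon)$. By negative dependence, we may assume that there are at most $k\beta^{-\epsilon/2}$ such lines, and at most as many crossings in each direction.

Every other loop meeting $S^-$ passes through one of the $O(\beta^{7\epsilon}\sqrt k)$ shuffles of the comb. By Lemma~\ref{lem:ewens}(ii), under $\P_\theta$ each shuffle lies on at most $\rho$ loops, except with superpolynomially small probability.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:initial}}
Let $b=\beta^{30\epsilon}$. By \eqref{eq:tilt} and Lemma~\ref{lem:tilt}, we may neglect events near $x$ of $\P_1$-probability at most $\beta^Ce^{-cb}$.

Take $b^{20}$ equally spaced time slices that avoid time $0$. Fill them with well separated boxes from Lemma~\ref{lem:boost}, with $T=\beta/b^{400}$ and $\delta=\epsilon/10$, and reflect each construction horizontally with probability $\frac12$. Group the boxes in $b\times b$ squares. In each square keep $b^2/4$ shuffles, chosen uniformly. Then the same fraction $q\asymp T^{-\delta}$ of the sites of every square enters a shuffle. Reveal everything else.

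We obtain a network whose vertices have degree at least $\beta^{0.99}$. Inside the boxes we draw lines as straight curves, and discard one closed current per box to keep the total zero. This does not affect $\psi$, so in estimating $\psi$ we may use the true trajectories.

\emph{Edge counts.} Condition on the slices. The number of edges between two shuffles is a sum of negatively dependent indicators, so it is within $\beta^{0.6}$ of its mean. A slice moves a line by $O(\sqrt{bT})$. Between slices, the heat kernel is constant on a square up to a factor $1+b^{-150}$, in the relevant range. Also, no edge lasts for more than $b^2$ slices. So for $b^{22}$ slices, Markov lines are within $b^{-100}$ in total variation of the following \emph{ideal chain}: a simple random walk which, at each slice, enters with probability $q$ a uniform shuffle of its square.

Choose $s_0$ by $qs_0^2=(\ell+1)(1-\lambda^{-2})\beta$, so that $s_0\le\beta^{1/2+\epsilon/10}$. In each square of the first slice, divide the shuffles equally into the types $0,\dots,\ell$. They play the role of pendants. Resolve all other shuffles, and then perform (c) and (d) in blocks of side $s_0$, opening a fraction $c_1$ of the edges at each vertex.

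The ideal chain reaches the first slice's shuffles after a geometric number of periods. In units of $s_0$, its displacement obeys a local limit theorem towards Brownian motion at an exponential time. The arguments of Section~\ref{sec:step} with $Z=\emptyset$ now apply, with at most $\beta^{1/1000}$ vertices per block. With high probability there are no large objects and all stars are created.

The Green function on the type $0$ vertices converges to $\beta^{-1}$ times the sum of the continuum Green function and $(1-\lambda^{-2})^{-1}$ times the identity. The stars have degree $(a_0(1-\lambda^{-2})+o(1))\beta$. So the edge counts of $\N_0$, divided by $\beta$, converge to those of \eqref{eq:fixed}. The tagged line closes with probability $o(1)$, by Lemma~\ref{lem:sampling}(i).

\emph{The function $\psi$.} By compatibility it suffices to show that $\bar\psi=\sum_p\omega(p)\psi(p)$ is $o(\beta)$. Here $\omega$ is a probability weight on the dual points of the original lattice, smooth on the scale $s_0$ and symmetric about a vertical side of a block.

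Consider first the network of all shuffles. Group its edges by starting time into $b^{17}$ slabs of $b^3$ slices each. Under $\P_1$ the contributions of the slabs to $\bar\psi$ are $1$-dependent, once edges lasting more than $b^2$ slices are excluded. Each contribution is symmetric, by reflection. An edge of duration $u$ contributes a stochastic integral of size at most $Cbu/s_0^2$, so a slab contributes at most $C\beta b^{-16}$. Hoeffding's inequality gives $|\bar\psi|\le C\beta b^{-7}$.

The subsequent resolutions change $\bar\psi$ by averages of \eqref{eq:splice}, and in each of these sums at most $\beta b^{12}$ terms are relevant. By Lemma~\ref{lem:sampling}(ii), the changes are within $o(\beta)$ of their values for the ideal chain, which vanish by reflection. Operation (c) also changes $\bar\psi$ by $o(\beta)$, since the selected lines are evenly spread. This proves the proposition. \qed

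\end{document}
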